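\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\e{\varepsilon}
\def\p{\partial}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\U{\mathcal U}
\def\N{\mathcal N}
\def\TT{\mathcal T}
\def\LL{\mathcal L}
\def\ub{\bar u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Periodic ideal MHD]{Long-time existence and the sharp stability time for periodic ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ideal incompressible MHD equations on $\T^d$, $d\ge2$, near a constant Diophantine magnetic field. Perturbations of size $\e$ in a high Sobolev space stay regular, and of size $O(\e)$ in a lower one, for times of order $\e^{-2}\log(1/\e)$. The local theory gives $\e^{-1}$. The new time scale is optimal, logarithm included: for every Diophantine field, every $s>1$ and every $N$, some perturbation of size $\e$ in $H^N$ becomes large in $H^s$ within a time $O(\e^{-2}\log(1/\e))$.

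The obstacle is a family of small divisors that degenerate with the largest frequency. Following an idea of Ionescu and Pusateri, we divide by them only below a threshold depending on $\e$. Above the threshold we use a good unknown and a conservation law that come from the relabeling symmetry of the fluid.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Ideal MHD and Alfv\'en waves}
The velocity $v$ and the magnetic field $b$ of an incompressible, inviscid, perfectly conducting fluid satisfy
\begin{equation}\label{MHD}
\p_tv+v\cdot\nabla v+\nabla p=b\cdot\nabla b,\qquad \p_tb+v\cdot\nabla b=b\cdot\nabla v,\qquad \dv v=\dv b=0 .
\end{equation}
We work on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$. The means of $v$ and $b$ are conserved, and a Galilean transformation removes the first. We therefore write $b=B+h$ with $B\in\R^d$, and assume throughout that $v$ and $h$ have mean zero. The fields $Z^\pm=v\pm h$ solve
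\begin{equation}\label{Els}
(\p_t\mp B\cdot\nabla)Z^\pm+Z^\mp\cdot\nabla Z^\pm+\nabla p=0 .
\end{equation}
They describe two families of Alfv\'en waves, which travel in opposite directions and interact only with each other.

\subsection{Local regularity}
For $N>d/2+1$, data in $H^N$ generate a unique local solution, which can be continued as long as $\nabla v$ and $\nabla b$ stay bounded; see \cite{Sch,CKS}. For perturbations of size $\e$, energy estimates for \eqref{Els} give a lifespan $\gtrsim\e^{-1}$. Cobb and Fanelli \cite{CF} improved the local time in two dimensions when the whole magnetic field is small compared with the velocity. See also \cite{LY} for recent lifespan estimates, and \cite{Gi} for the local theory at low regularity.

\subsection{Global regularity in Euclidean spaces}
In the whole space, localized waves of opposite families eventually separate. Bardos, Sulem and Sulem \cite{BSS} used this to prove that small localized perturbations of $B\ne0$ are global. The theory was developed further by He--Xu--Yu \cite{HXY}, Cai--Lei \cite{CL} and Wei--Zhang \cite{WZ}.

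\subsection{Long-time regularity on tori}
On a torus the two families never separate. A possible substitute is the condition
\begin{equation}\label{Dio}
|B\cdot k|\ge c_B|k|^{-\tau}\qquad\text{for all }k\in\Z^d\setminus\{0\},
\end{equation}
which holds for almost every $B$, with some $c_B>0$ and $\tau\ge1$. Chen, Zhang and Zhou \cite{CZZ} proved global stability under \eqref{Dio} when either viscosity or resistivity is present. Among the many later works we mention \cite{XJL}, and \cite{FGZ} for velocity damping. All of these rely on dissipation. For the ideal system we know of no earlier improvement of the time $\e^{-1}$ that holds for all small periodic perturbations of a non-zero constant field.

The difficulty is visible in \eqref{Els}. A normal form for the interaction of $Z^+$ with the mode $l$ of $Z^-$ divides by $2B\cdot l$. This loses $\tau$ derivatives when $l$ is the largest frequency.

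Ionescu and Pusateri \cite{IP} met the same kind of loss for gravity-capillary water waves on $\T^2$, and reached times $\e^{-5/3+}$. They use the small divisors only below an $\e$-dependent frequency, and treat the remaining interactions through the structure of a well-chosen unknown. This approach was taken up in \cite{FGI} for Schr\"odinger and Klein--Gordon equations, and in \cite{FMM}, where the water wave lifespan is raised to $\e^{-2}$. Those equations are dispersive, and their nearly resonant interactions gain regularity. Alfv\'en waves do not disperse, and there is no such gain in \eqref{Els}.

\subsection{The main theorems}
From now on $d\ge2$ and $B$ satisfies \eqref{Dio}. All constants may depend on $d$, $B$, $c_B$ and $\tau$.

\begin{theorem}\label{Th1}
Let $s\ge0$ and $A\ge1$. There are $N=N(s,A)$, $\e_0=\e_0(s,A)>0$ and $C=C(s)$ with the following property. If $v_0,h_0$ are divergence-free, have mean zero, and
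\[
\|(v_0,h_0)\|_{H^N}\le\e\le\e_0,
\]
then the solution of \eqref{MHD} with data $(v_0,B+h_0)$ exists in $H^N$ on $[0,A\e^{-2}\log(1/\e)]$. On this interval
\[
\|(v,h)(t)\|_{H^s}\le C\e .
\]
\end{theorem}

\begin{theorem}\label{Th2}
Let $s>1$ and $N\ge s+d$. There is $A=A(s,N)$ such that, for every small $\e>0$, there are data as above with $\|(v_0,h_0)\|_{H^N}\le\e$ whose solution exists up to a time $t_*\le A\e^{-2}\log(1/\e)$ and satisfies
\[
\|(v,h)(t_*)\|_{H^s}\ge\e^{-1}.
\]
\end{theorem}

Let $T_{N,s}(\e)$ be the supremum of the times up to which all solutions with data of size $\le\e$ in $H^N$ exist and stay in the unit ball of $H^s$. The two theorems show that, for $s>1$ and $N\geq N_0(s)$,
\[
T_{N,s}(\e)\approx_{N,s}\e^{-2}\log(1/\e)\qquad\text{as }\e\to0 .
\]
Theorem \ref{Th2} does not assert that the solution breaks down. By scaling, Theorem \ref{Th1} also says that perturbations of size one of the strong field $\e^{-1}B$ live for a time $A\e^{-1}\log(1/\e)$.

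\begin{remark}
Some arithmetic assumption on $B$ is needed. Let $d=3$ and $B\cdot k=0$ with $k\in\Z^3\setminus\{0\}$. Choose $e\in\Z^3\setminus\{0\}$ orthogonal to $k$, and let $l=k\times e$. Then
\[
h=\e\cos\big(l\cdot x+tB\cdot l-\e t|l|^2\cos(k\cdot x)\big)\,e,\qquad v=h+\e\cos(k\cdot x)\,l
\]
is an exact solution. Its $H^s$ norm is of order one already at time $\e^{-1-1/s}$.
\end{remark}

\subsection{Main ideas and sketch of the proof}

\subsubsection*{A semilinear equation}
A theorem of Arnold and Moser straightens the initial magnetic field. The system then takes its classical Lagrangian form \cite{New}, a constrained wave equation with operator $\Box=\p_t^2-(B\cdot\nabla)^2$; compare \cite{AZ,Gi}. As in the work of Ebin and Marsden \cite{EM} on the Euler equations, the constraint costs no derivative. We obtain $\Box u=\N(u)$, with $\N$ cubic.

This alone does not improve the lifespan. On modes with $B\cdot k\approx0$ the equation behaves like $\p_t^2y=O(\e^2)y$, which allows exponential growth at the rate $\e$.

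\subsubsection*{Low frequencies}
We truncate at $K=\e^{-\delta}$ and integrate by parts in time, as in \cite{IP}. The resonant cubic terms do not affect the moduli of the amplitudes, because their coefficients are real and symmetric. A reality property plays the same role in \cite{IP}. This gives a very accurate approximate solution.

\subsubsection*{High frequencies}
The main new step is to show that errors grow at most like a fixed power of $\e^{-1}$ times $e^{C\e^2t}$. We write a perturbation of the flow map $X$ as $(\nabla X)\eta$. In the unknown $\eta$ the linearized equation has no potential term, and it can be written as a conservation law. Here we divide by $B\cdot k$ only in the smooth coefficients, never in the unknown. We combine the resulting estimate with a second one, in which the terms of size $\e$ have been removed.

\subsubsection*{Sharpness}
We perturb two colliding Alfv\'en waves at a very high frequency $m$, almost orthogonal to $B$. A short-wave limit in the spirit of \cite{LH}, followed by averaging, leads to an explicit $4\times4$ system with a positive eigenvalue. To pass to the nonlinear problem we use a high-order approximate solution, as in Grenier's method \cite{Gr}.

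\subsection{Organization}
Section \ref{S2} derives the semilinear equation and reduces Theorem \ref{Th1} to two propositions. These are proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} contains the proof of Theorem \ref{Th2}.

\section{Definitions, lemmas, and the two main propositions}\label{S2}

\subsection{Notation}
We write $a\in\T^d$ for the Lagrangian variable and $\langle f\rangle$ for the mean of $f$. Set
\[
D=B\cdot\nabla,\qquad \p_\pm=\p_t\pm D,\qquad \Box=\p_+\p_-,\qquad \kappa_k=B\cdot k .
\]
Let $\Pi$ be the Leray projection, with symbol $\Pi_k$ and $\Pi_0=I$. Let $P_K$ be the projection on the frequencies $|k|\le K$. For vector fields, $(\nabla f)_{ij}=\p_jf_i$.

A \emph{weight} is an even function $\omega:\Z^d\to[1,\infty)$ with $\omega(k+l)\le\omega(k)\omega(l)$. We use the algebra norms
\[
\|f\|_r=\sum_k(1+|k|)^r|\widehat f(k)|\quad(r\ge0),\qquad \|f\|_\omega=\sum_k(1+|k|)\,\omega(k)|\widehat f(k)| .
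\]
For $r\geq1$ the first is a special case of the second. For either norm we let
\[
\|\p f\|=\|\p_+f\|+\|\p_-f\|,\qquad [f]=\|f\|+\|\p f\| .
\]
By \eqref{Dio}, $\|D^{-1}f\|_r\lesssim\|f\|_{r+\tau}$ if $\langle f\rangle=0$. The index $N$ is always taken so large that the computations below are classical.

\subsection{Lagrangian coordinates}
We use the following theorem of Arnold \cite{Ar} and Moser \cite{Mo} on vector fields on the torus.

\smallskip
\emph{Given $j\ge1$ and $c>0$, there are $n$ and $c'>0$ with the following property. If $\|f\|_{C^n(\T^d)}\le c'$, then there are $\xi\in\R^d$ and a diffeomorphism $X=a+U(a)$ of $\T^d$, with $\|U\|_{C^j}\le c$, such that $DX=(B+\xi+f)\circ X$.}

\begin{lemma}\label{straight}
For every $R$ there is $N$ such that the following holds. If $\|(v_0,h_0)\|_{H^N}\le\e$ and $\e$ is small, there is a volume-preserving diffeomorphism $X_0=a+U_0$ with $\langle U_0\rangle=0$ and $DX_0=(B+h_0)\circ X_0$. Moreover
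\[
\|U_0\|_{j+1}+\|v_0\circ X_0\|_j\le C_j\e\qquad\text{for all }j\le R,
\]
where $C_j$ does not depend on $R$.
\end{lemma}

\begin{proof}
Apply the theorem to $f=h_0$, and translate $a$ so that $\langle U_0\rangle=0$. Since $\dv h_0=0$, Liouville's formula gives $D\det\nabla X_0=0$. By \eqref{Dio} the determinant is constant, hence equal to $1$. Taking means in the conjugacy equation now gives $\xi=0$. Thus $U_0=D^{-1}(h_0\circ X_0)$. The bounds follow from the chain rule, since $X_0$ is close to the identity in as many derivatives as we wish.
\end{proof}

Let $X(t)=a+U(t)$ solve $\p_tX=v\circ X$ with $X(0)=X_0$, and let $F=\nabla X$. Both $DX$ and $b\circ X$ solve $\p_tw=(\nabla v\circ X)w$, so they coincide. Consequently
\begin{equation}\label{EL}
v\circ X=\p_tU,\qquad h\circ X=DU,\qquad \det F=1,\qquad \langle U\rangle=0 .
\end{equation}
The momentum equation becomes $\Box U=-(\nabla p)\circ X$, that is, $\Pi(F^T\Box U)=0$.

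\subsection{The semilinear equation}
Our unknown is $u=\Pi U$.

\begin{lemma}\label{semi}
There is $\delta_0=\delta_0(d)>0$ such that, for every weight $\omega$, the following holds on the ball $\|u\|_\omega<\delta_0$ of divergence-free fields, with constants independent of $\omega$.

(i) There is a unique small field $\U(u)$ with $\Pi\,\U(u)=u$ and $\det(I+\nabla\U(u))=1$. It is analytic in $u$, and
\[
\U(u)=u+\tfrac12\nabla\Delta^{-1}\tr(\nabla u\nabla u)+O(u^3).
\]

(ii) For every curve $u(t)$, with $F=I+\nabla\U(u)$,
\begin{equation}\label{fact}
\Pi\big(F^T\Box\,\U(u)\big)=\TT(u)\big(\Box u-\N(u)\big).
\end{equation}
Here $\TT(u)=\Pi F^T\U'(u)=I+O(u)$ is an invertible operator on divergence-free fields, analytic in $u$. The field $\N(u)$ has mean zero, and is an analytic function of $(u,\p_+u,\p_-u)$, bilinear in the last two arguments. It vanishes to third order, with cubic part
\begin{equation}\label{N3}
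\N_3(u)=-\Pi\big(\nabla u^T\,\nabla\pi(u)\big),\qquad \pi(u)=\Delta^{-1}\tr(\nabla\p_+u\,\nabla\p_-u).
\end{equation}
\end{lemma}

\begin{proof}
Write $\det(I+M)=1+\tr M+q(M)$, and note that $\langle q(\nabla U)\rangle=0$ for every periodic $U$. The conditions in (i) are equivalent to
\[
U=u-\nabla\Delta^{-1}q(\nabla U).
\]
The last term is a polynomial in $U$, bounded for $\|\cdot\|_\omega$ and vanishing to second order. So (i) follows by contraction.

For (ii), note that $|\Pi_kl|\le\min(|l|,|k-l|)$. Therefore
\[
\|\Pi(\nabla f^Tg)\|_\omega\lesssim\|f\|_\omega\|g\|_\omega,
\]
which gives the properties of $\TT$. Since $\U$ commutes with translations,
\begin{equation}\label{boxU}
\Box\,\U(u)=\U'(u)\Box u+\U''(u)[\p_+u,\p_-u].
\end{equation}
The last term is a gradient, equal to $\nabla\pi(u)$ to leading order. Hence \eqref{fact} and \eqref{N3} hold with
\[
\N(u)=-\TT(u)^{-1}\Pi\big(\nabla\U(u)^T\,\U''(u)[\p_+u,\p_-u]\big).
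\]
Finally, at a given time we may prescribe $\p_t^2u$ so that $\Box u=\N(u)$. Then $F^T\Box\,\U(u)$ is a gradient. So $\Box\,\U(u)$ is a gradient composed with a volume-preserving map, and $\langle\N(u)\rangle=\langle\Box\,\U(u)\rangle=0$.
\end{proof}

As long as $U$ is small, we thus have $U=\U(u)$ and
\begin{equation}\label{main}
\Box u=\N(u).
\end{equation}
If $[u]_1$ stays small, then $\nabla v$ and $\nabla b$ stay bounded by \eqref{EL}, and the solution of \eqref{MHD} continues. It therefore suffices to prove a priori bounds for \eqref{main}.

Conversely, small smooth data $(u,\p_tu)(0)$, divergence-free and with mean zero, define data for \eqref{MHD} through $U=\U(u)$ and \eqref{EL}.

\subsection{The two main propositions}
The first proposition compares an exact and an approximate solution, at all frequencies. We write $\N'(\ub)y$ for the linearization of $\N$, which involves $y$ and $\p_\pm y$.

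\begin{proposition}\label{stab}
Let $r\ge1$ and $C_0\ge1$. There is $C_1=C_1(r,C_0)$ such that the following holds for small $\e$. Assume that the divergence-free curves $\ub$ and $u_{\rm ap}$ satisfy, on $[0,T]$,
\begin{gather}
[\ub]_{r+\tau+1}\le C_0\e,\qquad \|\Box\ub-\N(\ub)\|_{r+\tau+1}\le\e^{10},\label{bg}\\
[u_{\rm ap}-\ub]_r\le\e^{10},\qquad\|\Box u_{\rm ap}-\N(u_{\rm ap})\|_r\le\rho,\notag
\end{gather}
where $\rho\, e^{C_1\e^2T}\le\e^{16}$. If $u$ solves \eqref{main} and $[u-u_{\rm ap}]_r\le\rho$ at $t=0$, then $u$ exists on $[0,T]$ and
\[
[u-u_{\rm ap}]_r\le\e^{-5}\rho\, e^{C_1\e^2t}.
\]
\end{proposition}

The second proposition concerns the frequencies below the threshold
\[
K=\e^{-\delta}.
\]
We write $K^C$ for powers of $K$ whose exponent depends only on $\tau$. Finitely many of them occur, and we fix $\delta=\delta(\tau)\in(0,1)$ so small that each is at most $\e^{-1/10}$.

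If $\langle u\rangle=0$ and $P_Ku=u$, we split $u=u^++u^-$ and define the amplitudes $c^\pm_k$ by
\begin{equation}\label{amp}
u^\pm=\pm(2D)^{-1}\p_\pm u=\sum_{0<|k|\le K}c_k^\pm(t)\,e^{i(k\cdot a\pm\kappa_kt)}.
\end{equation}
Let $|c|_r=\sum_{\pm,k}(1+|k|)^r|c_k^\pm|$. Then
\[
[u]_r\lesssim|c|_{r+1}\lesssim K|c|_r,\qquad |c|_r\lesssim[u]_{r+\tau},
\]
and
\begin{equation}\label{cdot}
\dot c_k^\pm=\pm(2i\kappa_k)^{-1}e^{\mp i\kappa_kt}\,\widehat{\Box u}(k).
\end{equation}

\begin{proposition}\label{low}
Let $r\ge1$ and $C_0\ge1$, and let $\e$ be small depending on them. Let $u=P_Ku$ be real, divergence-free and of mean zero. Assume that, on $[0,T]$ with $T\le\e^{-21/10}$,
\[
\Box u=P_K\N(u)+f,\qquad\|f\|_r\le\e^5,\qquad|c(0)|_r\le C_0\e .
\]

(i) Then $\sum_{\pm,k}(1+|k|)^r\big||c^\pm_k(t)|-|c^\pm_k(0)|\big|\le\e^{7/4}$ on $[0,T]$.

(ii) If $d=2$ and only $c^+_{\pm e_1}$ and $c^-_{\pm e_2}$ are non-zero at $t=0$, then $|c(t)-c(0)|_r\le\e^{7/4}$ on $[0,T]$.
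\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th1}]
Let $r\ge s+1$ be an integer and $T=A\e^{-2}\log(1/\e)$. Let $\ub$ solve $\Box\ub=P_K\N(\ub)$ with data $P_K(u,\p_tu)(0)$. Lemma \ref{straight} and Proposition \ref{low}(i) show that $\ub$ exists on $[0,T]$ and that $[\ub]_{r+\tau+1}\le C_0\e$, with $C_0$ depending only on $r$. This fixes $C_1$.

Choose $r'$ with $\delta(r'-r-\tau-1)\ge AC_1+20$, and set $\rho=\e^{AC_1+20}$. If $N$ is large and $\e$ is small, the same two results give $[\ub]_{r'}+[u]_{r'}(0)\lesssim_{r'}\e$. Hence
\[
\|(1-P_K)\N(\ub)\|_{r+\tau+1}\le\rho,\qquad [u-\ub]_r(0)\le\rho .
\]
Proposition \ref{stab}, with $u_{\rm ap}=\ub$, gives $[u]_r\le2C_0\e$ on $[0,T]$. By \eqref{EL}, $v$ and $h$ are $O(\e)$ in $C^r$.
\end{proof}

\section{Energy estimates I: the good unknown}\label{S3}

In this section we prove Proposition \ref{stab}. We assume \eqref{bg}, and constants may depend on $r$ and $C_0$. Set
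\begin{gather*}
F=I+\nabla\U(\ub),\qquad G=F^TF,\qquad \mathcal R=\Box\ub-\N(\ub),\\
\Omega_t=F^T\p_tF-\p_tF^TF,\qquad\Omega_D=F^TDF-DF^TF,\qquad\Gamma=F^T\Box F-\Box F^TF .
\end{gather*}

\subsection{The linearized equation}
Given a divergence-free curve $y$, the good unknown is
\[
\eta=F^{-1}\U'(\ub)y .
\]

\begin{lemma}\label{good}
We have $\dv\eta=0$, $y=\Pi(F\eta)$ and $[\eta]_r\approx[y]_r$. Moreover,
\begin{align}
\TT(\ub)\big(\Box y&-\N'(\ub)y\big)+(\TT'(\ub)y)\mathcal R\notag\\
&=\Pi\big[F^T(F\Box\eta+\p_+F\,\p_-\eta+\p_-F\,\p_+\eta)+\Gamma\eta\big]\label{lin1}\\
&=\Pi\big[\p_t(G\p_t\eta)-D(GD\eta)+\Omega_t\p_t\eta-\Omega_DD\eta+\Gamma\eta\big].\label{lin2}
\end{align}
The matrices $\Omega_t,\Omega_D,\Gamma$ are antisymmetric and have mean zero, and
\begin{equation}\label{Om}
\p_t\Omega_t-D\Omega_D=\Gamma,\qquad\|\Omega_t\|_{r+\tau}\lesssim\e,\qquad\|\Gamma\|_{r+\tau}\lesssim\e^{10}.
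\end{equation}
\end{lemma}

\begin{proof}
Let $Y=F\eta$. Differentiating $\Pi\,\U(u)=u$ gives $\Pi Y=y$. Differentiating $\det F=1$ gives $\tr(F^{-1}\nabla Y)=0$, which is $\dv\eta=0$ by Piola's identity. The norms are equivalent because $y=\eta+\Pi((F-I)\eta)$.

Now differentiate \eqref{fact} in the direction $y$. Since $\nabla Y^Tw+\nabla w^TY=\nabla(Y\cdot w)$ for every $w$, the left side of \eqref{fact} contributes $\Pi(F^T\Box Y-\Box F^TY)$. Substituting $Y=F\eta$ gives \eqref{lin1}. The identities $2F^T\p_tF=\p_tG+\Omega_t$ and $2F^TDF=DG+\Omega_D$ then give \eqref{lin2}.

The identity in \eqref{Om} is immediate. For every field $w$,
\[
F^T\nabla w-\nabla w^TF=\nabla(F^Tw)-\big(\nabla(F^Tw)\big)^T .
\]
This matrix has mean zero and depends only on $\Pi(F^Tw)$. Take $w=\p_t\U(\ub)$, $D\,\U(\ub)$ and $\Box\,\U(\ub)$. In the last case $\Pi(F^Tw)=\TT(\ub)\mathcal R$ by \eqref{fact}, and the bounds follow from \eqref{bg}.
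\end{proof}

\subsection{The linear estimate}

\begin{lemma}\label{linest}
There is $C\geq1$ such that, if $\Box y=\N'(\ub)y+f$, then
\[
[y]_r(t)\lesssim\e^{-2}e^{C\e^2t}[y]_r(0)+\e^{-2}\int_0^te^{C\e^2(t-t')}\|f(t')\|_r\,dt' .
\]
\end{lemma}

\begin{proof}
All norms are $\|\cdot\|_r$, and differential inequalities are meant in integrated form. Let $\Phi=\|f\|+\e^{10}[\eta]$.

\smallskip
\emph{Step 1: the derivatives of $\eta$.} We have $\|F-I\|\lesssim\e$ and $\|\p_\pm F-\nabla\p_\pm\ub\|\lesssim\e^2$. So \eqref{lin1} gives first $\|\Box\eta\|\lesssim\e\|\p\eta\|+\Phi$, and then
\[
\Box\eta=-\Pi\big(\nabla\p_+\ub\,\p_-\eta+\nabla\p_-\ub\,\p_+\eta\big)+O(\e^2\|\p\eta\|+\Phi).
\]
Let $z=\eta+\Pi(\nabla\ub\,\eta)$. The first term on the right cancels in $\Box z$. Since $\N$ is cubic, we also have $\|\nabla\Box\ub\|\lesssim\e^3$. Therefore
\[
\|\Box z\|\lesssim\e^2\|\p\eta\|+\e^3\|\eta\|+\Phi .
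\]
Now $\Box z=\p_\mp(\p_\pm z)$, and translations are isometries. Hence
\begin{equation}\label{E1}
\frac d{dt}\|\p z\|\lesssim\e^2\|\p\eta\|+\e^3\|\eta\|+\Phi,\qquad\|\p\eta\|\lesssim\|\p z\|+\e\|\eta\| .
\end{equation}

\smallskip
\emph{Step 2: a conservation law.} Let $\Psi=D^{-1}\Omega_t$. By \eqref{Om}, $\|\Psi\|\lesssim\e$ and $\p_t\Psi=\Omega_D+D^{-1}\Gamma$. Thus
\[
\Omega_t\p_t\eta-\Omega_DD\eta=D(\Psi\p_t\eta)-\p_t(\Psi D\eta)+(D^{-1}\Gamma)D\eta .
\]
Define $J_0=\Pi(G\p_t\eta-\Psi D\eta)$ and $J_1=\Pi(GD\eta-\Psi\p_t\eta)$. Then \eqref{lin2} becomes
\[
\p_tJ_0=DJ_1+f_1,\qquad \p_t\eta=J_0+r_0,\qquad J_1=D\eta+r_1,
\]
where $\|f_1\|\lesssim\Phi$ and $\|r_0\|+\|r_1\|\lesssim\e\|\p\eta\|$. The point is that $r_0$ and $r_1$ contain no undifferentiated $\eta$.

Let $\nu_k=(\kappa_k^2+\e^4)^{1/2}$ and
\[
n_k=\big(|\widehat\eta(k)|^2+\nu_k^{-2}|\widehat{J_0}(k)|^2\big)^{1/2}.
\]
When we differentiate $n_k^2/2$, the terms that do not involve $r_0,r_1,f_1$ add up to $\e^4\nu_k^{-2}\Re\big(\widehat\eta\cdot\overline{\widehat{J_0}}\big)$. This is at most $\e^2n_k^2$. Hence
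\[
\dot n_k\le\e^2n_k+|\widehat{r_0}(k)|+|\widehat{r_1}(k)|+\e^{-2}|\widehat{f_1}(k)| .
\]
The sum $\mathfrak n=\sum_k(1+|k|)^rn_k$ therefore satisfies
\begin{equation}\label{E2}
\dot{\mathfrak n}\lesssim\e^2\mathfrak n+\e\|\p\eta\|+\e^{-2}\Phi,\qquad \|\eta\|\le\mathfrak n\lesssim\e^{-2}[\eta].
\end{equation}

\smallskip
\emph{Step 3: the energy.} Let $\mathcal E=\|\p z\|+\e\mathfrak n$. By \eqref{E1} and \eqref{E2},
\[
\|\p\eta\|+\e\|\eta\|\lesssim\mathcal E\lesssim\e^{-1}[\eta],\qquad \dot{\mathcal E}\lesssim\e^2\mathcal E+\e^{-1}\Phi\lesssim\e^2\mathcal E+\e^{-1}\|f\| .
\]
Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
Let $y=u-u_{\rm ap}$. As long as $[y]_r\le\e^{10}$, analyticity of $\N$ gives $\Box y=\N'(\ub)y+f$ with $\|f\|_r\lesssim\e^{10}[y]_r+\rho$. Lemma \ref{linest} and Gronwall's inequality yield
\[
[y]_r\lesssim\e^{-4}\rho\,e^{2C\e^2t}.
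\]
With $C_1=2C$ the right side is at most $\e^{12}$, so the bound propagates to $[0,T]$.
\end{proof}

\section{Energy estimates II: low frequencies}\label{S4}

In this section we prove Proposition \ref{low}. By continuity we may assume that $|c|_r\le2C_0\e$. Then \eqref{cdot} gives $|\dot c|_r\lesssim K^C\e^3$. Replacing $P_K\N(u)+f$ by $P_K\N_3(u)$ changes $\dot c$ by $O(K^C\e^4)$.

\subsection{The resonant terms}
Let $w^\pm=\p_\pm u=\pm2Du^\pm$. By \eqref{N3}, the Fourier coefficient of $\N_3(u)$ at $k$ is
\[
\sum_{\substack{k_0+k_1+k_2=k\\k_1+k_2\ne0}}\Pi_kk_0\;\frac{\big((k_1+k_2)\cdot\widehat u(k_0)\big)\big(k_1\cdot\widehat{w^-}(k_2)\big)\big(k_2\cdot\widehat{w^+}(k_1)\big)}{|k_1+k_2|^2}.
\]
Insert this in the equation for $c_k^+$, and split $\widehat u(k_0)$ using \eqref{amp}.

The terms containing $u^+(k_0)$ oscillate like $e^{-2it\kappa_{k_2}}$. Since $k_2\neq0$, they are never resonant. The terms containing $u^-(k_0)$ oscillate like $e^{-2it\kappa_{k_0+k_2}}$. They are resonant exactly when $k_2=-k_0=:l$ and $k_1=k$.

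Since $c^-_{-l}=\overline{c^-_l}$, the resonant terms add up to $iH_k^+c_k^+$. The equation for $c_k^-$ is obtained by changing $B$ to $-B$. In both cases
\begin{equation}\label{H}
H_k^\pm=\pm2\sum_{l\ne-k}\kappa_l\,\frac{|k\cdot c_l^\mp|^2}{|k+l|^2}\,(\Pi_kl)\otimes(\Pi_kl).
\end{equation}
These matrices are real and symmetric, and of size $O(K^C\e^2)$.

\subsection{The normal form}
All the other phases have modulus $\gtrsim K^{-\tau}$. Divide each non-resonant monomial by $i$ times its phase, and subtract the sum from $c$. The new amplitudes $\tilde c$ satisfy
\begin{equation}\label{NF}
|\tilde c-c|_r\lesssim K^C\e^3,\qquad \frac d{dt}\tilde c^\pm_k=iH^\pm_k\tilde c^\pm_k+\mathcal E^\pm_k,\qquad|\mathcal E|_r\lesssim K^C\e^4 .
\end{equation}
The exponent $C$ does not depend on $r$, because $(1+|k|)^r$ is submultiplicative.

The term $iH_k^\pm\tilde c_k^\pm$ does not change $|\tilde c_k^\pm|$. So the sum in (i) is $\lesssim K^C(\e^3+\e^4T)\lesssim\e^{9/5}$. This proves (i) and improves the continuity assumption.

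In case (ii), the same bound shows that the amplitudes which vanish initially have total size $O(\e^{9/5})$. In \eqref{H} for $H^+_{\pm e_1}$, the terms $l=e_2$ and $l=-e_2$ cancel, because $\kappa_l$ is odd and $|e_1+e_2|=|e_1-e_2|$. The same happens for $H^-_{\pm e_2}$. These four matrices are therefore $O(K^C\e^{18/5})$. By \eqref{NF}, the four remaining amplitudes change by $O(\e^{9/5})$. \qed

\section{Sharpness: instability of colliding Alfv\'en waves}\label{S5}

We now prove Theorem \ref{Th2}. We may assume that $s\le2$ and that $N$ is large. It suffices to find data of size $O(\e)$ in $H^N$ whose solution has size $\gtrsim\e^{-2}$ in $H^s$ at a time $O(\e^{-2}\log(1/\e))$.

\subsection{Reductions and parameters}
A two-dimensional solution with mean field $(B_1,B_2)$ gives a $d$-dimensional solution with mean field $B$, and $(B_1,B_2)$ is Diophantine. So we take $d=2$.

If $(v,b)$ is a solution on $\T^2$, then so is $Q^{-1}(v,b)(t,Qx)$ for every integer matrix $Q=\big(\begin{smallmatrix}p&q\\-q&p\end{smallmatrix}\big)\ne0$. We may therefore replace $B$ by $QB$. This vector is again Diophantine, and its direction can be chosen in a dense set. After rescaling time and amplitude, we may assume that
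\[
|B|=1,\qquad B_1,B_2>0,\qquad \mu:=B_1B_2>6^{-1/2}.
\]
Note that $\mu\le1/2$. We set $\lambda=\mu(3\mu^2-\frac12)^{1/2}>0$. The colliding waves are
\[
u_1=\e(e_2\sin\theta_1+e_1\sin\theta_2),\qquad\theta_1=a_1+B_1t,\qquad\theta_2=a_2-B_2t .
\]
Fix $C_0\geq1$ with $[u_1]_{\tau+2}\le C_0\e/2$, and let $C_1=C_1(1,C_0)$ be the constant of Proposition \ref{stab}.

Let $M=200/(s-1)$ and $M_1=\tau M+2$. Dirichlet's theorem gives $m\in\Z^2\setminus\{0\}$ with $|m|\lesssim\e^{-\tau M-1}$ and $|\kappa_m|\lesssim\e^{\tau M+1}$. By \eqref{Dio},
\[
\e^{-M}\le|m|\le\e^{-M_1},\qquad|\kappa_m|\le\e^M .
\]
Define
\[
M_2=M_1(N+1)+100,\qquad\sigma=\e^{M_2},\qquad A=M_2/\lambda .
\]
Define $t_*\le A\e^{-2}\log(1/\e)$ by $\sigma e^{\lambda\e^2t_*}=\e^{60}$. Finally, fix integers
\[
n_*\ge C_1A+M_2+200,\qquad r\ge n_*/\delta+\tau,
\]
and let $r'=r+20/\delta+20$. Implicit constants may depend on all these exponents, but not on $\e$.

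\subsection{The truncated system}
Consider the set of frequencies and the weight
\[
\Lambda=\{nm+l:\ |n|\le n_*,\ |l|\le K\},\qquad\omega(k)=\min_{k=nm+l}\e^{-|n|}(1+|l|)^r,
\]
where the minimum runs over $n\in\Z$ and $l\in\Z^2$. On $\Lambda$ it is attained at the decomposition with $|l|\le K$. Outside $\Lambda$ we have $\omega\ge\e^{-n_*}$. For every function $f$ and $0<|n|\le n_*$,
\begin{equation}\label{conv}
\|f\|_\omega\le\|f\|_{r+1},\qquad\|e^{inm\cdot a}f\|_\omega\lesssim|m|\e^{-|n|}\|f\|_{r+1}.
\end{equation}

Let $P_\Lambda$ be the projection on $\Lambda$, and let $u_{\rm ap}$ be a real solution of $\Box u_{\rm ap}=P_\Lambda\N(u_{\rm ap})$. It decomposes uniquely as
\[
u_{\rm ap}=\ub+y,\qquad\ub=P_Ku_{\rm ap},\qquad y=\sum_{0<|n|\le n_*}E_n\psi_n,
\]
where $E_n\psi:=\Pi(e^{inm\cdot a}\psi B)$ and the $\psi_n=P_K\psi_n$ are scalar. We have
\[
[y]_\omega\approx|m|\sum_n\e^{-|n|}[\psi_n]_r .
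\]
We give $\ub$ the same initial data as $u_1$. The data for $y$ are chosen in Subsection \ref{concl}. We work on an interval $[0,t_1]\subset[0,t_*]$ on which
\begin{equation}\label{boot}
[y]_\omega\le\e^{50}.
\end{equation}

The low part solves $\Box\ub=P_K\N(\ub)+f$, where $f=P_K(\N(\ub+y)-\N(\ub))$. As long as $[\ub]_{r+1}$ is small, $\|f\|_{r'}\lesssim K^{r'-r}\e^{50}\le\e^{29}$. Proposition \ref{low}(ii) and continuity give
\begin{equation}\label{ubar}
[\ub-u_1]_{r'-1}\lesssim\e^{7/4},\qquad\|\mathcal R\|_{r+9}\lesssim\e^{20},
\end{equation}
with $\mathcal R=\Box\ub-\N(\ub)$ as before. In particular \eqref{bg} holds with $r$ replaced by $1$, and we may use the notation of Section \ref{S3}.

\subsection{The high-frequency limit}
Introduce the scalar functions
\[
\alpha=B\cdot FB=1+B\cdot D\,\U(\ub),\qquad g=B\cdot GB=\alpha^2+\big(B^\perp\cdot D\,\U(\ub)\big)^2,
\]
where $B^\perp=(-B_2,B_1)$. Note that $\langle\alpha\rangle=1$. Define
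\begin{equation}\label{L}
\LL\psi=\frac\alpha g\Big[\p_t\Big(g\,\p_t\frac\psi\alpha\Big)-D\Big(g\,D\frac\psi\alpha\Big)\Big]=\Box\psi+\mathcal Q(\chi,\psi)-V\psi .
\end{equation}
Here
\[
\mathcal Q(\chi,\psi)=\tfrac12(\p_+\chi\,\p_-\psi+\p_-\chi\,\p_+\psi),\qquad\chi=\log\frac g{\alpha^2},\qquad V=\frac{\Box\alpha+\mathcal Q(\chi,\alpha)}{\alpha}.
\]

\begin{lemma}\label{WKB}
The coefficients $\psi_n$ satisfy $P_K\LL\psi_n=f_n$, where
\[
|m|\sum_n\e^{-|n|}\|f_n\|_r\lesssim\e^{19}[y]_\omega+\e^{20}\sigma .
\]
\end{lemma}

\begin{proof}
Fix $n$ and a function $\psi=P_K\psi$. Write $W\equiv W'$ if
\[
\|e^{-inm\cdot a}(W-W')\|_{r+1}\lesssim\e^{100}\big([\psi]_r+\|\p_t^2\psi\|_r\big).
\]
We have $|\kappa_{nm}|\lesssim\e^M$, and
\[
|\Pi_{nm+l}-B\otimes B|\lesssim\e^M(1+|l|)\qquad\text{for all }l\in\Z^2 .
\]
Each extra derivative of $\psi$ costs only a factor $K$, and the coefficients are controlled by \eqref{ubar}. So, modulo $\equiv$, the operator $D$ commutes with $E_n$, and $\Pi\mathsf A E_n=E_n(B\cdot\mathsf AB)$ for each coefficient matrix $\mathsf A$ of Section \ref{S3}.

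The good unknown $\eta$ of $E_n\psi$ solves $\Pi(F\eta)=E_n\psi$. On divergence-free fields, $\Pi F$ is invertible by a Neumann series in each of the norms $\|e^{-inm\cdot a}\,\cdot\,\|_j$, $j\le r+4$. Hence $\eta\equiv E_n(\psi/\alpha)$. The same holds after applying at most two of the derivatives $\p_t$, $D$.

Insert this in \eqref{lin2}. The antisymmetric matrices drop out, so that expression is $\equiv E_n\big(\frac g\alpha\LL\psi\big)$. Since $\TT(\ub)=\Pi G(\Pi F)^{-1}$, this is in turn $\equiv\TT(\ub)E_n\LL\psi$. Using \eqref{conv}, the bound on $\mathcal R$, and the invertibility of $\TT(\ub)$ for $\|\cdot\|_\omega$, we obtain
\begin{equation}\label{WKB2}
\big\|(\Box-\N'(\ub))E_n\psi-E_n\LL\psi\big\|_\omega\lesssim\e^{19}|m|\e^{-|n|}[\psi]_r .
\end{equation}
We have omitted $\p_t^2\psi$ on the right. It cancels on the left, so we may take it to be zero at the time considered.

Let $P'=P_\Lambda-P_K$. The equation for $y$ reads
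\[
P'(\Box-\N'(\ub))y=P'\N(\ub)+O([y]^2_\omega).
\]
The first term on the right only involves frequencies $\ge|m|/2$. Therefore
\[
\|P'\N(\ub)\|_\omega\lesssim\e^{-n_*}(K/|m|)^r\le\e^{20}\sigma .
\]
Finally, $P'E_n\LL\psi-E_nP_K\LL\psi$ only involves frequencies $\geq|m|/2$ of $(\LL-\Box)\psi$, so it obeys the bound in \eqref{WKB2}. Summing over $n$ and using \eqref{boot} proves the lemma.
\end{proof}

\subsection{Averaging}
Let $\psi=P_K\psi$ solve $P_K\LL\psi=f$. By \eqref{L}, the operator $\LL$ annihilates $\alpha$ and has a conserved quantity. We use both facts to remove the zero mode. Write
\[
\psi=\zeta(t)P_K\alpha+\psi',\qquad\zeta=\langle\psi\rangle,\qquad I=\langle g\,\p_t(\psi/\alpha)\rangle .
\]
Then $\langle\psi'\rangle=0$. Let $c$ be the amplitudes \eqref{amp} of $\psi'$, and set
\[
S=(c,\e^{-2}I,\e^2\zeta),\qquad|S|=|c|_r+\e^{-2}|I|+\e^2|\zeta| .
\]

\begin{lemma}\label{avg}
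We have $[\psi]_r\lesssim\e^{-2}|S|$ and $|\dot\zeta|\lesssim\e K|S|$. There is $\tilde S=S+O(\e|S|)$ such that
\[
\frac d{dt}\tilde S=\e^2L\tilde S+O\big(\e^{5/2}|S|+\e^{-3}\|f\|_r\big).
\]
Here $L$ is a constant operator of rank four, with $\|e^{tL}\|\lesssim e^{\lambda t}$ for $t\ge0$. It has an eigenvector $S^*=(c^*,0,0)$ with eigenvalue $\lambda$. This eigenvector represents a real function with frequencies $\pm e_1,\pm e_2$, and $(c^*)^+_{e_1}\ne0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the coefficients.} A direct computation gives $\pi(u_1)=2\e^2\mu\sin\theta_1\sin\theta_2$. By \eqref{boxU} and \eqref{ubar}, $\Box\alpha=D^2\pi(u_1)+O(\e^{11/4})$. Therefore
\begin{align*}
\alpha&=1+\gamma+O(\e^{7/4}),&\gamma&=\e\mu(\cos\theta_1+\cos\theta_2),\\
\chi&=\chi_2+O(\e^{11/4}),&\chi_2&=\e^2(B_1^2\cos\theta_1-B_2^2\cos\theta_2)^2,\\
V&=V_2+O(\e^{11/4}),&V_2&=\e^2(4\mu^2\cos\theta_1\cos\theta_2-2\mu\sin\theta_1\sin\theta_2).
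\end{align*}
The errors are measured in $[\,\cdot\,]_r$ for $\alpha$ and $\chi$, and in $\|\cdot\|_r$ for $V$. The choice of $r'$ also ensures that $(1-P_K)\alpha$ and $(1-P_K)(g/\alpha)$ are $O(\e^{20})$ in $[\,\cdot\,]_r$.

\smallskip
\emph{Step 2: the zero mode.} By definition,
\[
I=\langle g\rangle\dot\zeta+\langle g\,\p_t(\psi'/\alpha)\rangle+O\big(\e^{20}(|\zeta|+|\dot\zeta|)\big).
\]
Since $\langle\p_t\psi'\rangle=0$, it follows that
\begin{equation}\label{zdot}
\dot\zeta=\langle\psi'\p_t\gamma-\gamma\,\p_t\psi'\rangle+O(\e^{7/4}K|S|).
\end{equation}
This gives the first two assertions. Next, \eqref{L} gives $\dot I=\langle\frac g\alpha\LL\psi\rangle$. Since $(1-P_K)\LL\psi=(1-P_K)(\LL-\Box)\psi$, we get
\[
|\dot I|\lesssim\|f\|_r+\e^{20}[\psi]_r .
\]
The derivatives of the last two components of $S$ are thus admissible errors.

We have $\LL(\zeta\alpha)=\alpha(\ddot\zeta+\dot\zeta\,\p_t\log g)$, and $P_K\Box$ annihilates $\zeta(1-P_K)\alpha$. Taking the mean of $P_K\LL\psi=f$ gives $|\ddot\zeta|\lesssim\e^2K|S|+\|f\|_r$. On the frequencies $0<|l|\le K$ the equation therefore reads
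\begin{equation}\label{psi'}
\begin{split}
\Box\psi'={}&V_2\psi'-\mathcal Q(\chi_2,\psi')-2\p_t\gamma\,\langle\psi'\p_t\gamma-\gamma\,\p_t\psi'\rangle\\
&+O\big(\e^{11/4}K|S|+\|f\|_r\big).
\end{split}
\end{equation}

\smallskip
\emph{Step 3: the resonant terms.} By \eqref{cdot} and \eqref{psi'}, $\dot c=\e^2\mathcal V(t)c$ up to admissible errors. The entries of $\mathcal V(t)$ are trigonometric polynomials in $t$, with frequencies $2\kappa_j$, $|j|\le K+2$. Let $L$ be the time-independent part of $\mathcal V$. Let $\mathcal W(t)$ be the mean-zero primitive of $\mathcal V-L$, which has norm $O(K^C)$. Replacing $c$ by $c-\e^2\mathcal Wc$ gives the stated equation.

It remains to compute $L$. Each term in \eqref{psi'} is a product of plus waves $e^{i(k\cdot a+\kappa_kt)}$ and minus waves $e^{i(k\cdot a-\kappa_kt)}$. It is resonant for $c^+$ exactly when its minus frequencies add up to zero, and vice versa. Inspection shows that only four modes take part:
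\[
(\psi')^+=p_1\cos\theta_1+p_2\sin\theta_1+\dots,\qquad(\psi')^-=q_1\cos\theta_2+q_2\sin\theta_2+\dots
\]
In the average in \eqref{psi'}, products of a plus wave and a minus wave cancel, so this average equals $\e\mu(B_2q_2-B_1p_2)$. The three terms of \eqref{psi'} have the following resonant parts, divided by $\e^2$:
\[
\begin{array}{c|c|c}
&\text{for }c^+&\text{for }c^-\\\hline
V_2\psi'&2\mu^2q_1\cos\theta_1-\mu q_2\sin\theta_1&2\mu^2p_1\cos\theta_2-\mu p_2\sin\theta_2\\
-\mathcal Q(\chi_2,\psi')&2\mu^3q_2\sin\theta_1&2\mu^3p_2\sin\theta_2\\
\text{last term}&2\mu^2(\mu q_2-B_1^2p_2)\sin\theta_1&2\mu^2(\mu p_2-B_2^2q_2)\sin\theta_2
\end{array}
\]
By \eqref{cdot}, the two columns are to be equated with
\[
2B_1(p_2'\cos\theta_1-p_1'\sin\theta_1)\qquad\text{and}\qquad-2B_2(q_2'\cos\theta_2-q_1'\sin\theta_2),
\]
where primes on $p_j,q_j$ denote derivatives in $\e^2t$. With $\beta=\mu/2-2\mu^3$, the operator $L$ is thus given by
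\begin{align*}
B_1p_1'&=\beta q_2+\mu^2B_1^2p_2,&B_1p_2'&=\mu^2q_1,\\
B_2q_1'&=-\beta p_2-\mu^2B_2^2q_2,&B_2q_2'&=-\mu^2p_1,
\end{align*}
and vanishes on all other components. Eliminating $p_1$ and $q_1$,
\[
\begin{pmatrix}p_2\\q_2\end{pmatrix}''=-\mu\begin{pmatrix}\beta&\mu^2B_2^2\\\mu^2B_1^2&\beta\end{pmatrix}\begin{pmatrix}p_2\\q_2\end{pmatrix}.
\]
The matrix on the right has the eigenvalues $-\mu\beta\pm\mu^4$. These are $\lambda^2$ and $\mu^2(\mu^2-\frac12)<0$. So $L$ has the simple eigenvalues $\pm\lambda$ and two simple imaginary ones. The eigenvector for $\lambda$ is real, with $(p_2,q_2)=(B_2,-B_1)$. In particular $(c^*)^+_{e_1}=(p_1-ip_2)/2\ne0$.
\end{proof}

\subsection{Conclusion}\label{concl}
Let $S_n$ be the vector of Lemma \ref{avg} associated with $\psi_n$. We choose the data
\[
S_{\pm1}(0)=\e\sigma|m|^{-1}S^*,\qquad S_n(0)=0\quad\text{for }|n|\ge2 .
\]
Then $y(0)$ is real, and $[y]_{N+1}(0)\lesssim|m|^{N+1}\sigma\le\e$. The data of $u_{\rm ap}$ therefore define data for \eqref{MHD} of size $O(\e)$ in $H^N$. Let $u$ be the corresponding solution of \eqref{main}.

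\smallskip
\emph{Step 1: growth of the truncated solution.} Let $\mathcal S=|m|\sum_n\e^{-|n|}|S_n|$, so that $[y]_\omega\lesssim\e^{-2}\mathcal S$. By Lemmas \ref{WKB} and \ref{avg}, the errors in the equations for the $\tilde S_n$, summed with the same weights, are $O(\e^{5/2}\mathcal S+\e^{17}\sigma)$. Since $\e^{5/2}t_*\le\e^{1/3}$, Duhamel's formula and Gronwall's inequality give
\[
\mathcal S(t)\lesssim\sigma e^{\lambda\e^2t}\le\e^{60}.
\]
This improves \eqref{boot}, so we may take $t_1=t_*$. Using Duhamel's formula once more,
\begin{equation}\label{final}
S_1(t_*)=\e^{61}|m|^{-1}\big(S^*+O(\e^{1/3})\big),\qquad[y]_1\lesssim\e^{59}.
\end{equation}

\smallskip
\emph{Step 2: the exact solution.} Since $\omega\ge\e^{-n_*}$ outside $\Lambda$, we have $\|(1-P_\Lambda)\N(u_{\rm ap})\|_1\le\e^{n_*}$. We apply Proposition \ref{stab} in the norm $\|\cdot\|_1$, with $\rho=\e^{n_*}$. It shows that $u$ exists on $[0,t_*]$ and that $[u-u_{\rm ap}]_1\le\e^{200}$.

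\smallskip
\emph{Step 3: return to Eulerian variables.} Let $X=a+\U(u)$. By \eqref{EL},
\[
j:=\big(\curl(v+h)\big)\circ X=\curl\Pi\big((\nabla X)^T\p_+\U(u)\big).
\]
The right side is an analytic function of $(u,\p_+u)$, from $\|\cdot\|_1$ to $\|\cdot\|_0$. We expand it at $\ub$ and compute its Fourier coefficient at $m+e_1$, at time $t_*$.

The term of order zero is smooth, and contributes $O(|m|^{-1})$. The quadratic remainder and the difference $u-u_{\rm ap}$ contribute $O(\e^{118})$. As in Lemma \ref{good}, the term linear in $y$ is
\[
\curl\Pi\big(G\p_+\eta+(\Omega_t+\Omega_D)\eta\big),
\]
where $\eta$ is the good unknown of $y$. As in Lemma \ref{WKB}, its coefficient at $m+e_1$ agrees, up to $O(\e^{118})$, with that of
\[
\sum_n\curl E_n\big(g\,\p_+(\psi_n/\alpha)\big).
\]
The terms with $n\ne1$ contribute $O(|m|^{-1})$. For $n=1$, Lemma \ref{avg} gives
\[
g\,\p_+(\psi_1/\alpha)=\p_+\psi_1'+O(\e K|S_1|).
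\]
The coefficient of $\p_+\psi_1'$ at $e_1$ has modulus $2B_1|c^+_{e_1}|$. The curl supplies a factor $\approx|m|$, because $m$ is almost orthogonal to $B$. By \eqref{final},
\[
|\widehat j(t_*,m+e_1)|\gtrsim\e^{61}.
\]

Finally, $X$ is uniformly bi-Lipschitz and $0<s-1\le1$. So composition with $X$ is bounded on $H^{s-1}$, and
\[
\|(v,h)(t_*)\|_{H^s}\gtrsim\|j(t_*)\|_{H^{s-1}}\gtrsim|m|^{s-1}\e^{61}\ge\e^{-139}.
\]
This completes the proof of Theorem \ref{Th2}. \qed

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi and P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{Ar} V. I. Arnold, Small denominators I. Mapping the circle onto itself, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 25 (1961).

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988).

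\bibitem{CKS} R. Caflisch, I. Klapper and G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, \emph{Comm. Math. Phys.} 184 (1997).

\bibitem{CL} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 228 (2018).

\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022).

\bibitem{CF} D. Cobb and F. Fanelli, Els\"asser formulation of the ideal MHD and improved lifespan in two space dimensions, \emph{J. Math. Pures Appl.} 169 (2023).

\bibitem{EM} D. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. of Math.} 92 (1970).

\bibitem{FGZ} H. Fang, P. Gui and Y. Zhou, Global stability and asymptotic behavior for incompressible ideal MHD equations with velocity damping term, arXiv:2512.23263.

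\bibitem{FGI} R. Feola, B. Gr\'ebert and F. Iandoli, Long time solutions for quasi-linear Hamiltonian perturbations of Schr\"odinger and Klein--Gordon equations on tori, arXiv:2009.07553.

\bibitem{FMM} R. Feola, R. Montalto and F. Murgante, Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves, arXiv:2604.20968.

\bibitem{Gi} M. Giardi, Ideal MHD below the classical well-posedness threshold, arXiv:2609.01093.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{HXY} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, \emph{Ann. PDE} 4 (2018).

\bibitem{IP} A. D. Ionescu and F. Pusateri, Long-time existence for multi-dimensional periodic water waves, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{LY} M. Li and H. Yuan, The estimate of lifespan for ideal incompressible MHD systems, arXiv:2610.39137.

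\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991).

\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966).

\bibitem{New} W. A. Newcomb, Lagrangian and Hamiltonian methods in magnetohydrodynamics, \emph{Nucl. Fusion Suppl.} 2 (1962).

\bibitem{Sch} P. G. Schmidt, On a magnetohydrodynamic problem of Euler type, \emph{J. Differential Equations} 74 (1988).

\bibitem{WZ} D. Wei and Z. Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, \emph{Anal. PDE} 10 (2017).

\bibitem{XJL} Y. Xie, Q. Jiu and J. Liu, Sharp decay estimates and asymptotic stability for incompressible MHD equations without viscosity or magnetic diffusion, arXiv:2402.08913.

\end{thebibliography}

\end{document}
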